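\documentclass[reqno]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Hsp}{\mathcal{H}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rs}{\rightsquigarrow}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Equivariant amenability and standard real subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
De Commer and De Ro showed that, for a compact or discrete quantum group $\G$, an inclusion of $\sigma$-finite $\G$-dynamical von Neumann algebras is equivariantly amenable exactly when it is strongly equivariantly amenable. We give a short proof. It rests on one Hahn--Banach separation, and on the formula which recovers the modular conjugation from the projection onto the self-adjoint vectors. No non-commutative $L^p$-spaces, interpolation or self-polar forms are needed. Our argument for the discrete case works for every locally compact quantum group. In particular, a second countable locally compact quantum group is amenable if and only if its dual is co-amenable.
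\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

Amenability of a group action on a von Neumann algebra was defined in \cite{AD79} by means of an equivariant conditional expectation. For an inclusion $A\subseteq B$ of von Neumann algebras on which a locally compact quantum group $\G$ acts, two versions of this notion were introduced in \cite{DCDR24a}. The inclusion is \emph{equivariantly amenable} if some equivariant, possibly non-normal, conditional expectation maps $B$ onto $A$. It is \emph{strongly equivariantly amenable} if $L^2(A)$ is weakly contained in $L^2(B)$ as a $\G$-$A$-$A$-correspondence.

The second property always implies the first \cite[Theorem 4.3]{DCDR24a}. The converse was obtained for trivial $\G$ by Bannon, Marrakchi and Ozawa \cite[Corollary A.2]{BMO20}. For discrete $\G$ and the inclusion $\C\subseteq L^\infty(\G)$, it is Tomatsu's theorem \cite{Tom06}. The main theorem of De Commer and De Ro \cite[Theorem 3.1]{DCDR24b} is the following.

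\medskip\noindent
\textbf{Theorem \ref{TheoCompact}.} \textit{For a compact quantum group $\G$, an equivariant unital normal inclusion $A\subseteq B$ of $\sigma$-finite $\G$-W$^*$-algebras is equivariantly amenable if and only if it is strongly equivariantly amenable.}
\medskip

Their proof, which is the only one we know of, has three stages. A Morita equivalence first reduces the problem to representations of a cotensor product. Norms of positive tensors are then compared through an interpolation theorem of Junge and Parcet \cite{JP10} for non-commutative $L^p$-spaces, which extends work of Pisier \cite{Pis95} and Haagerup \cite{Haa93}. Finally, as in \cite{BMO20}, Woronowicz's theory of self-polar forms \cite{Wor74} allows one to pass to arbitrary tensors.

The proof in Sections \ref{SecApprox} and \ref{SecCompact} uses none of these stages. Let $E:B\to A$ be a conditional expectation and $\phi$ a faithful normal state on $A$. The modular conjugation of $A$ is determined by the distances
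\[
\dist(a\xi_\phi,A_{\sa}\xi_\phi)^2=\inf_{z\in A_{\sa}}\phi(|a-z|^2),\qquad a\in A.
\]
By the Schwarz inequality, this infimum is unchanged if $(A,\phi)$ is replaced by $(B,\phi\circ E)$. A separation argument approximates $\phi\circ E$ by normal states in such a way that all these infima converge. This gives isometries $L^2(A)\to L^2(B)$ which intertwine the left actions and, in the limit, the modular conjugations. They therefore also intertwine the right actions in the limit. If $\G$ is compact and $E$ is equivariant, the approximating states can be taken asymptotically invariant, and the theorem follows.

In \cite[Theorem 3.5]{DCDR24b}, the discrete case is deduced from the compact one by duality. In Section \ref{SecLC} we prove it directly, by applying the same lemmas to dual weights. Discreteness plays no role there, so we obtain more:

\medskip\noindent
\textbf{Theorem \ref{TheoLC}.} \textit{The same equivalence holds for discrete quantum groups, and indeed for all locally compact quantum groups.}

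\medskip\noindent
\textbf{Corollary \ref{CorAmen}.} \textit{A locally compact quantum group $\G$ with $L^\infty(\G)$ $\sigma$-finite is amenable if and only if its dual is co-amenable.}
\medskip

The general locally compact case was left open in \cite{DCDR24b}, and the duality between amenability and co-amenability is still listed as an open problem in \cite{CDRK26}.

Several of the ingredients are classical. Replacing a singular state by normal states through convexity is Day's method \cite{Day57}, which Connes combined with the Powers--St\o rmer inequality \cite{Con76}. Our use of the Krein--\v{S}mulian theorem is in the spirit of \cite{Haa75a}. Formula \eqref{EqRvD} is due to Rieffel and Van Daele \cite{RvD77}, and the infima above are related to the calculus of forms of Pusz and Woronowicz \cite{PW75}. Proposition \ref{PropIso} is an asymptotic form of Takesaki's result that a faithful normal conditional expectation is compatible with the modular conjugations \cite{Tak72}. For a recent characterization of injectivity through possibly singular extensions of a faithful normal state, see \cite[Corollary 4.6]{KW26}.

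\medskip\noindent
\textbf{Notation and conventions.} Inner products are linear in the second variable. We view a vector $\eta\in H$ as an operator $\C\to H$ with adjoint $\eta^*=\langle\eta,\cdot\,\rangle$, and we put $\omega_{\eta,\eta'}(x)=\langle\eta,x\eta'\rangle$. For an operator $X$ we write $|X|^2=X^*X$. Inclusions of von Neumann algebras are unital and normal.

\subsection{Von Neumann algebras}
A von Neumann algebra $B$ acts on its standard Hilbert space $L^2(B)$ by $\pi_B$, which we usually suppress, and by $\rho_B(b)=J_B\pi_B(b)^*J_B$. A normal state $\omega$ is represented by a unique vector $\xi_\omega$ in the positive cone. The Powers--St\o rmer inequality \cite[Lemma 2.10]{Haa75b} reads
\begin{equation}\label{EqPS}
\|\xi_\omega-\xi_{\omega'}\|^2\le\|\omega-\omega'\|.
\end{equation}
If $\omega$ is faithful, then $\xi_\omega$ is cyclic and separating, with modular conjugation $J_B$. By the Krein--\v{S}mulian theorem, a convex subset of $B$ is $\sigma$-weakly closed once it contains the limits of its \emph{bounded} $\sigma$-weakly convergent nets.

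For a Hilbert space $H$, let $\Col_H(B)$ be the space of bounded operators $X:L^2(B)\to L^2(B)\otimes H$ such that $Xb'=(b'\otimes1)X$ for all $b'\in B'$. In terms of an orthonormal basis $(e_k)$ of $H$, these are the columns $(x_k)$ over $B$ for which $|X|^2=\sum_k x_k^*x_k$ is bounded. The unit ball of $\Col_H(B)$ is $\sigma$-weakly compact. For compact quantum groups we only need $\Col_\C(B)=B$.

\subsection{Quantum groups}
Let $\G=(M,\Delta)$ be a locally compact quantum group \cite{KV03}, with $M=L^\infty(\G)$ acting standardly on $L^2(\G)$. A \emph{$\G$-W$^*$-algebra} is a von Neumann algebra $B$ with a right action $\beta:B\to B\bar\otimes M$. Its canonical implementation \cite{Vae01} is a unitary $U_\beta\in\mcB(L^2(B))\bar\otimes M$ satisfying
\[
\beta(b)=U_\beta(b\otimes1)U_\beta^*,\qquad (\id\otimes\Delta)U_\beta=U_{\beta,12}U_{\beta,13}.
\]
We put $U_\beta(\mu)=(\id\otimes\mu)U_\beta$ for $\mu\in M_*$.

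Let $(A,\alpha)\subseteq(B,\beta)$ be an equivariant inclusion, so that $\beta|_A=\alpha$. A conditional expectation $E:B\to A$ is \emph{equivariant} if
\begin{equation}\label{EqEquiv}
E\big((\id\otimes\mu)\beta(b)\big)=(\id\otimes\mu)\alpha(E(b)),\qquad b\in B,\ \mu\in M_*.
\end{equation}
Strong equivariant amenability means that
\begin{equation}\label{EqWeak}
\Big\|\sum_{k=1}^n\pi_A(a_k)U_\alpha(\mu_k)\rho_A(a_k')\Big\|\le\Big\|\sum_{k=1}^n\pi_B(a_k)U_\beta(\mu_k)\rho_B(a_k')\Big\|
\end{equation}
for all $\mu_k\in M_*$ and all $a_k,a_k'$ in the closed linear span of the slices $(\id\otimes\mu)\alpha(a)$. We will obtain \eqref{EqWeak} for all $a_k,a_k'\in A$. Like the authors of \cite{DCDR24b}, we quote the easier implication from \cite[Theorem 4.3]{DCDR24a}: \emph{for any locally compact quantum group, a strongly equivariantly amenable inclusion admits an equivariant conditional expectation.}

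If $\G$ is compact with Haar state $\Phi$, then $P=(\id\otimes\Phi)\beta$ is a faithful normal conditional expectation onto the fixed point algebra. For every faithful normal state $\omega$ on $B$ with $\omega=\omega\circ P$, one has \cite[Propositions 2.4 and 4.3]{Vae01}
\begin{equation}\label{EqInvVec}
U_\beta(\xi_\omega\otimes\eta)=\xi_\omega\otimes\eta,\qquad\eta\in L^2(\G).
\end{equation}

\section{Asymptotic intertwiners via convexity}\label{SecApprox}

\subsection{Approximation by normal states}

\begin{Lem}\label{LemSep}
Let $\psi$ be any state on a $\sigma$-finite von Neumann algebra $B$. There is a net $(\omega_\lambda)$ of faithful normal states on $B$ such that
\[
\inf\omega_\lambda(C)\to\inf\psi(C)
\]
for every non-empty $\sigma$-weakly closed convex set $C\subseteq B_+$.
\end{Lem}

\begin{proof}
Fix such sets $C_1,\dots,C_n$ and $0<\varepsilon<1$, and put $d_k=\inf\psi(C_k)$. Let $Q$ be the set of $b\in B_{\sa}$ satisfying
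\[
b\ge\sum_{k=1}^n t_k(c_k-d_k1)\qquad\text{for some } c_k\in C_k \text{ and } t_k\ge0 \text{ with } \sum_k t_k=1.
\]
Then $Q$ is convex, $Q+B_+\subseteq Q$, and $\psi\ge0$ on $Q$.

We check that $Q$ is $\sigma$-weakly closed. Let $b_j\to b$ be a bounded net in $Q$, with data $t_{j,k}$ and $c_{j,k}$. Passing to a subnet, we may assume $t_{j,k}\to t_k$. If $t_k>0$, the positive elements $c_{j,k}$ are eventually bounded, so we may assume that they converge to some $c_k\in C_k$. If $t_k=0$, we drop the positive term $t_{j,k}c_{j,k}$ from the inequality. In the limit we get $b\ge\sum_{t_k>0}t_k(c_k-d_k1)$, so $b\in Q$.

Since $-\varepsilon1\notin Q$, the Hahn--Banach theorem gives a hermitian $\omega\in B_*$ with $\inf\omega(Q)>-\varepsilon\omega(1)$. It is non-zero, and it is positive because $Q+B_+\subseteq Q$. After rescaling it is a state with $\inf\omega(C_k)\ge d_k-\varepsilon$ for all $k$. If $\omega_0$ is a faithful normal state, then $(1-\varepsilon)\omega+\varepsilon\omega_0$ is faithful, and is at least $(1-\varepsilon)(d_k-\varepsilon)$ on $C_k$.

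Letting the finite family grow and $\varepsilon$ tend to $0$, we get a net with $\liminf_\lambda\inf\omega_\lambda(C)\ge\inf\psi(C)$ for all $C$. The singletons $\{c\}$ and $\{\|c\|1-c\}$ show that $\omega_\lambda(c)\to\psi(c)$ for each $c\in B_+$. Hence also $\limsup_\lambda\inf\omega_\lambda(C)\le\inf\psi(C)$.
\end{proof}

\begin{Lem}\label{LemCons}
The net of Lemma \ref{LemSep} has the following properties.
\begin{enumerate}
\item If $\Theta$ is a normal $*$-preserving linear map from a von Neumann algebra into $B$ and $\psi\circ\Theta=0$, then $\|\omega_\lambda\circ\Theta\|\to0$.
\item If $\mathcal Y\subseteq\Col_H(B)$ is non-empty, convex and $\sigma$-weakly closed, then
\[
\inf_{X\in\mathcal Y}\omega_\lambda(|X|^2)\to\inf_{X\in\mathcal Y}\psi(|X|^2).
\]
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The set $C=\{\|\Theta\|1+\Theta(x)\mid x=x^*,\ \|x\|\le1\}\subseteq B_+$ is convex and $\sigma$-weakly compact. For every state $\omega$ we have $\inf\omega(C)=\|\Theta\|-\|\omega\circ\Theta\|$.

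(2) Take $C=\{b\in B_+\mid b\ge|X|^2\text{ for some }X\in\mathcal Y\}$. For each vector $\zeta$, the function $X\mapsto\|X\zeta\|^2$ is convex and $\sigma$-weakly lower semicontinuous. In particular $C$ is convex. If a bounded net $b_j\ge|X_j|^2$ converges to $b$, then $(X_j)$ is bounded as well. It has a cluster point $X\in\mathcal Y$, and $b\ge|X|^2$. So $C$ is $\sigma$-weakly closed, and Lemma \ref{LemSep} applies.
\end{proof}

\subsection{Standard real subspaces}
Let $S=J\nabla^{1/2}$ be the Tomita operator of a normal semifinite faithful weight $\chi$, acting on a GNS-space $\Hsp$ with GNS-map $\Lambda$. We call
\[
K=K_\chi=\{\zeta\in D(S)\mid S\zeta=\zeta\}
\]
its \emph{standard real subspace}. It is the closure of the set of vectors $\Lambda(x)$ with $x=x^*$. For a faithful normal state $\omega$ on $B$, we thus have $K_\omega=\overline{B_{\sa}\xi_\omega}$.

Let $p$ be the orthogonal projection onto $K$ for the real inner product $\re\langle\cdot,\cdot\rangle$. Put $R=(1+\nabla)^{-1}$ and $T=\nabla^{1/2}R=(R-R^2)^{1/2}$. Then \cite{RvD77}
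\begin{equation}\label{EqRvD}
p=(1+S)R=R+JT.
\end{equation}
Indeed, $(1+S)R\zeta$ lies in $K$, and for $\kappa=S\kappa\in K$ we have
\[
\re\langle\kappa,(1+S)R\zeta\rangle=\re\langle\kappa,R\zeta\rangle+\re\langle S\kappa,SR\zeta\rangle=\re\langle\kappa,(1+\nabla)R\zeta\rangle=\re\langle\kappa,\zeta\rangle.
\]
Since $R$ is linear and $JT$ is anti-linear, it follows that $R=\frac12(p-ipi)$.

Now let $w_\lambda:\Hsp\to\Hsp'$ be a net of linear isometries. For a real-linear bounded operator $x$ on $\Hsp$ and a bounded net of such operators $x_\lambda$ on $\Hsp'$, we write
\[
x_\lambda\rs x\ \text{ along }(w_\lambda)\qquad\text{if}\qquad x_\lambda w_\lambda-w_\lambda x\to0\ \text{ strongly}.
\]
This relation is preserved by sums and products, and it can be checked on a total set of vectors if the operators are all linear or all anti-linear.

\begin{Lem}\label{LemJ}
Let $K\subseteq\Hsp$ be a standard real subspace with modular conjugation $J$, and let $K_\lambda\subseteq\Hsp'$ be standard real subspaces which all have modular conjugation $J'$. Suppose that
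\[
\dist(w_\lambda\zeta,K_\lambda)\to\dist(\zeta,K)
\]
for all $\zeta$ in a dense subset of $\Hsp$. Then $J'\rs J$ along $(w_\lambda)$.
\end{Lem}

\begin{proof}
Let $p_\lambda,R_\lambda,T_\lambda$ be the operators associated with $K_\lambda$. Distance functions are $1$-Lipschitz, so the hypothesis holds for all $\zeta\in\Hsp$. If $p\zeta=\zeta$, it gives $(1-p_\lambda)w_\lambda\zeta\to0$. If $p\zeta=0$, it gives
\[
\|p_\lambda w_\lambda\zeta\|^2=\|\zeta\|^2-\dist(w_\lambda\zeta,K_\lambda)^2\to0.
\]
Hence $p_\lambda\rs p$. By \eqref{EqRvD}, we get $R_\lambda\rs R$ and $J'T_\lambda\rs JT$. Approximating $(r-r^2)^{1/2}$ uniformly on $[0,1]$ by polynomials, we also get $T_\lambda\rs T$. Therefore
\[
(J'w_\lambda-w_\lambda J)T=J'(w_\lambda T-T_\lambda w_\lambda)+(J'T_\lambda w_\lambda-w_\lambda JT)\to0
\]
strongly. As $T$ has dense range, the lemma follows.
\end{proof}

\subsection{The isometries}\label{SecIso}
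Let $A\subseteq B$ be $\sigma$-finite, let $E:B\to A$ be a conditional expectation, and let $\phi$ be a faithful normal state on $A$. Choose $(\omega_\lambda)$ as in Lemma \ref{LemSep} for $\psi=\phi\circ E$. Write $\xi_\lambda=\xi_{\omega_\lambda}$ and $\phi_\lambda=\omega_\lambda|_A$, and define isometries
\[
v_\lambda:L^2(A)\to L^2(B),\qquad a\xi_{\phi_\lambda}\mapsto a\xi_\lambda,\qquad a\in A.
\]
They satisfy $v_\lambda\pi_A(a)=\pi_B(a)v_\lambda$ for all $a\in A$.

\begin{Prop}\label{PropIso}
In this setting, the following statements hold.
\begin{enumerate}
\item $\|v_\lambda a\xi_\phi-a\xi_\lambda\|\to0$ for all $a\in A$.
\item $J_B\rs J_A$ along $(v_\lambda)$.
\item If the inclusion is $\G$-equivariant and $U_\beta\rs U_\alpha$ along $(v_\lambda\otimes1)$, then it is strongly equivariantly amenable.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) Lemma \ref{LemCons}(1), applied to the map $a\mapsto a-\phi(a)1$ on $A$, gives $\|\phi_\lambda-\phi\|\to0$. So $\xi_{\phi_\lambda}\to\xi_\phi$ by \eqref{EqPS}.

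(2) Let $a\in A$. For $z\in B_{\sa}$, the Schwarz inequality gives $\psi(|a-z|^2)\ge\phi(|a-E(z)|^2)$, with equality if $z\in A_{\sa}$. By Lemma \ref{LemCons}(2) for $\mathcal Y=a-B_{\sa}$,
\[
\dist(a\xi_\lambda,K_{\omega_\lambda})^2=\inf_{z\in B_{\sa}}\omega_\lambda(|a-z|^2)\to\inf_{z\in B_{\sa}}\psi(|a-z|^2)=\inf_{z\in A_{\sa}}\phi(|a-z|^2)=\dist(a\xi_\phi,K_\phi)^2.
\]
In view of (1), Lemma \ref{LemJ} applies.

(3) Along $(v_\lambda)$ we have $\pi_B(a)\rs\pi_A(a)$, and hence $\rho_B(a)\rs\rho_A(a)$ by (2). Each $\mu\in M_*$ is of the form $\omega_{\eta,\eta'}$, so also $U_\beta(\mu)\rs U_\alpha(\mu)$. Let $x$ and $y$ be the operators on the left and the right of \eqref{EqWeak}. Then $y\rs x$, and so $\|x\zeta\|=\lim_\lambda\|yv_\lambda\zeta\|\le\|y\|\|\zeta\|$ for all $\zeta\in L^2(A)$.
\end{proof}

For trivial $\G$, this already shows that a conditional expectation forces ${}_AL^2(A)_A$ to be weakly contained in ${}_AL^2(B)_A$. That is the hard implication of \cite[Corollary A.2]{BMO20} in the $\sigma$-finite case.

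\section{Equivariant amenability for compact quantum groups}\label{SecCompact}

\begin{Theorem}\label{TheoCompact}
Let $\G$ be a compact quantum group. For an equivariant unital normal inclusion $(A,\alpha)\subseteq(B,\beta)$ of $\sigma$-finite $\G$-W$^*$-algebras, the following conditions are equivalent:
\begin{enumerate}
\item The inclusion is equivariantly amenable.
\item The inclusion is strongly equivariantly amenable.
\end{enumerate}
\end{Theorem}

\begin{proof}
The implication $(2)\Rightarrow(1)$ was recalled after \eqref{EqWeak}. Conversely, let $E:B\to A$ be an equivariant conditional expectation. The map $P=(\id\otimes\Phi)\beta$ preserves $A$ and commutes with $E$ by \eqref{EqEquiv}. Choose a faithful normal state $\phi$ on $A$ with $\phi=\phi\circ P|_A$, and use the notation of Section \ref{SecIso}.

Since $\psi=\psi\circ P$, Lemma \ref{LemCons}(1) for $\Theta=\id-P$ gives $\|\omega_\lambda-\omega_\lambda\circ P\|\to0$. By \eqref{EqPS} and Proposition \ref{PropIso}(1), we get $\|v_\lambda\xi_\phi-\xi_{\omega_\lambda\circ P}\|\to0$. So \eqref{EqInvVec} yields
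\[
U_\beta(v_\lambda\xi_\phi\otimes\eta)\approx v_\lambda\xi_\phi\otimes\eta,\qquad\eta\in L^2(\G),
\]
where $\approx$ means that the difference tends to $0$. As $v_\lambda$ is left $A$-linear, we find for $a\in A$ that
\begin{align*}
U_\beta(v_\lambda\otimes1)(a\xi_\phi\otimes\eta)&=\beta(a)U_\beta(v_\lambda\xi_\phi\otimes\eta)\approx\beta(a)(v_\lambda\xi_\phi\otimes\eta)\\
&=(v_\lambda\otimes1)\alpha(a)(\xi_\phi\otimes\eta)=(v_\lambda\otimes1)U_\alpha(a\xi_\phi\otimes\eta).
\end{align*}
The last equality uses \eqref{EqInvVec} for $\phi$. Thus $U_\beta\rs U_\alpha$, and Proposition \ref{PropIso}(3) gives (2).
\end{proof}

\begin{Rem}
The discrete case can now be obtained as in \cite{DCDR24b}. For discrete $\G$, the crossed products $A\rtimes\G\subseteq B\rtimes\G$ are again $\sigma$-finite. Each of the two amenability properties holds for $A\subseteq B$ exactly when it holds for this inclusion with its dual action, by \cite[Proposition 2.6]{DR24} and \cite[Propositions 5.27, 5.28 and Theorem 6.4]{DCDR24a}. The next section does not use these duality results.
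\end{Rem}

\section{Discrete and locally compact quantum groups}\label{SecLC}

\begin{Theorem}\label{TheoLC}
Let $\G$ be a discrete quantum group or, more generally, any locally compact quantum group. An equivariant unital normal inclusion of $\sigma$-finite $\G$-W$^*$-algebras is equivariantly amenable if and only if it is strongly equivariantly amenable.
\end{Theorem}

The unitary $U_\beta$ is a product of two modular conjugations, one of which belongs to $B\rtimes\G$. We will therefore repeat the proof of Proposition \ref{PropIso}(2) for dual weights. All that is needed is a substitute for $B_{\sa}$ which is $\sigma$-weakly closed and stable under $E$.

\subsection{Dual weights}
Put $H=L^2(\G)$, and let $V$ be the right multiplicative unitary of $\G$, so $\Delta(x)=V(x\otimes1)V^*$. It is the left multiplicative unitary of the dual $\check\G=(\check M,\check\Delta)$. Let $\check\Lambda,\check S,\check J,\check K$ be the GNS-map, Tomita operator, modular conjugation and standard real subspace of the left Haar weight of $\check\G$, realized on $H$. For $\mu\in\mcB(H)_*$, write $m_\mu=(\mu\otimes\id)(V^*)$.

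We use three standard facts. The first two are in \cite[Section 1]{KV03}. The third is in \cite[Sections 3 and 4]{Vae01}; see \cite[Section 1]{DCDR24a} for the passage to right actions.
\begin{itemize}
\item[(F1)] $m_\mu\check\Lambda(x)=\check\Lambda((\mu\otimes\id)\check\Delta(x))$ for all $x$ in the domain of $\check\Lambda$.
\item[(F2)] The elements $(\mu\otimes\id)(V)$ form a $\sigma$-strong$^*$ core for the antipode of $\G$. The antipode sends $(\mu\otimes\id)(V)$ to $m_\mu$, and $1$ to $1$.
\item[(F3)] For a faithful normal state $\omega$ on $(B,\beta)$, the dual weight $\tilde\omega$ on $B\rtimes\G$ has a GNS-construction on $L^2(B)\otimes H$. Its modular conjugation is $\tilde J_B=U_\beta(J_B\otimes\check J)$, independently of $\omega$. Its Tomita operator satisfies
\[
\tilde S\,\beta(b^*)(c\xi_\omega\otimes\eta)=\beta(c^*)(b\xi_\omega\otimes\check S\eta),\qquad b,c\in B,\ \eta\in D(\check S),
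\]
and the vectors $\beta(b^*)(c\xi_\omega\otimes\eta)$ span a core for $\tilde S$.
\end{itemize}
We also need that any standard real subspace $K$ satisfies
\begin{equation}\label{EqDual}
\zeta\in K\iff\langle J\kappa,\zeta\rangle\in\R\ \text{ for all }\kappa\in K.
\end{equation}
This holds because $S=S^{**}$, while $S^*=JSJ$ has domain $JK+iJK$ and fixes $JK$ pointwise.

\begin{Lem}\label{LemK}
A vector $y\in H$ lies in $\check K$ if and only if $m_{\omega_{\theta,\theta}}y\in\check K$ for all $\theta\in H$.
\end{Lem}

\begin{proof}
By (F1), $m_\mu$ preserves $\check K$ when $\mu$ is hermitian. Conversely, the condition on $y$ implies that $m_\mu y\in\check K$ for all hermitian $\mu$. By (F2), there is a net $(\mu_j)$ such that $(\mu_j\otimes\id)(V)\to1$ and $m_{\mu_j}\to1$ $\sigma$-strongly$^*$. The adjoint functional $\bar\mu_j$ satisfies $m_{\bar\mu_j}=((\mu_j\otimes\id)V)^*$. Hence $y=\lim_j m_{(\mu_j+\bar\mu_j)/2}\,y\in\check K$.
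\end{proof}

\subsection{Self-adjoint columns}
For $X=(x_k)\in\Col_H(B)$, the column $(\beta(x_k))$ is the operator
\[
U_{\beta,12}X_{13}U_\beta^*:L^2(B)\otimes H\to L^2(B)\otimes H\otimes H.
\]
Given $\theta\in H$ and $\Omega\in H\otimes H$, put
\[
X[\Omega,\theta]=(1\otimes\Omega^*)U_{\beta,12}X_{13}U_\beta^*(1\otimes\theta).
\]
This expression is $\sigma$-weakly continuous in $X$ and norm continuous in $\Omega$. It belongs to $B$, since
\begin{equation}\label{EqSlice}
X[\theta'\otimes e_k,\theta]=(\id\otimes\omega_{\theta',\theta})\beta(x_k).
\end{equation}
We can therefore define a $\sigma$-weakly closed real subspace of $\Col_H(B)$ by
\[
Z_B=\{X\mid X[V(\theta\otimes\check J\kappa),\theta]\in B_{\sa}\ \text{ for all }\theta\in H,\ \kappa\in\check K\}.
\]
For a classical discrete group, the condition reads $x_{g^{-1}}=\beta_{g^{-1}}(x_g^*)$. It says that the $x_g$ are the Fourier coefficients of a formally self-adjoint element of the crossed product.

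\begin{Prop}\label{PropZ}
For every faithful normal state $\omega$ on $B$, the set $Z_B\xi_\omega$ is a dense subset of $K_{\tilde\omega}$.
\end{Prop}

\begin{proof}
Write $U=U_\beta$, $J=J_B$ and $\xi=\xi_\omega$. Fix $X\in\Col_H(B)$, and put $y_\zeta=(\zeta^*\otimes1)U^*X\zeta\in H$ for $\zeta\in L^2(B)$. We show that $X\in Z_B$ and $X\xi\in K_{\tilde\omega}$ are both equivalent to
\begin{equation}\label{EqReal}
y_\zeta\in\check K\quad\text{for all }\zeta\in L^2(B).
\end{equation}

By polarization, an operator on $L^2(B)\otimes H$ is self-adjoint as soon as its expectation in each elementary tensor is real. So $X\in Z_B$ if and only if the operators
\[
\Gamma_\kappa=(1\otimes1\otimes(\check J\kappa)^*)V_{23}^*U_{12}X_{13}U^*,\qquad\kappa\in\check K,
\]
are self-adjoint. From $V_{23}U_{12}V_{23}^*=U_{12}U_{13}$ we get $V_{23}^*U_{12}=U_{12}V_{23}^*U_{13}^*$, and hence
\[
\langle\zeta\otimes\theta,U^*\Gamma_\kappa U(\zeta\otimes\theta)\rangle=\langle\zeta\otimes\theta\otimes\check J\kappa,V_{23}^*(U^*X)_{13}(\zeta\otimes\theta)\rangle=\langle\check J\kappa,m_{\omega_{\theta,\theta}}y_\zeta\rangle.
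\]
By \eqref{EqDual} and Lemma \ref{LemK}, these numbers are all real exactly when \eqref{EqReal} holds.

Next, consider the columns $X_{b,\kappa}=\beta(b^*)(b\otimes\kappa)$ for $b\in B$ and $\kappa\in\check K$. By (F3), $X_{b,\kappa}\xi\in K_{\tilde\omega}$ and
\[
(1+\tilde S)\beta(b^*)(c\xi\otimes\kappa)=(X_{b+c,\kappa}-X_{b,\kappa}-X_{c,\kappa})\xi.
\]
The real span of the vectors $\beta(b^*)(c\xi\otimes\kappa)$ is a core for $\tilde S$, since $D(\check S)=\check K+i\check K$. So the real span of the $X_{b,\kappa}\xi$ is dense in $K_{\tilde\omega}$.

Put $b'=JbJ\in B'$. As $\tilde J_B=U(J\otimes\check J)=(J\otimes\check J)U^*$, we have
\[
\tilde J_BX_{b,\kappa}\xi=(J\otimes\check J)(b^*\otimes1)U^*(b\xi\otimes\kappa)=(b'\otimes1)^*U(b'\xi\otimes\check J\kappa).
\]
Using $(b'\otimes1)X=Xb'$, we obtain
\[
\langle\tilde J_BX_{b,\kappa}\xi,X\xi\rangle=\langle\check J\kappa,y_{b'\xi}\rangle.
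\]
Since $B'\xi$ is dense, applying \eqref{EqDual} to $K_{\tilde\omega}$ and to $\check K$ shows that $X\xi\in K_{\tilde\omega}$ is equivalent to \eqref{EqReal}.

Thus $Z_B=\{X\mid X\xi\in K_{\tilde\omega}\}$. In particular $Z_B$ contains every $X_{b,\kappa}$, which gives the density.
\end{proof}

\subsection{Proof of Theorem \ref{TheoLC}}
Again, only one implication needs a proof. Let $E:B\to A$ be an equivariant conditional expectation, and use the notation of Section \ref{SecIso} with any faithful normal state $\phi$ on $A$.

View $\Col_H(A)\subseteq\Col_H(B)$ entrywise. For $X=(x_k)\in\Col_H(B)$, put $E(X)=(E(x_k))$. The Schwarz inequality, applied to finite partial sums, shows that $E(X)\in\Col_H(A)$ and
\[
|E(X)|^2\le E(|X|^2).
\]
By \eqref{EqEquiv}, \eqref{EqSlice} and norm continuity in $\Omega$, we have $E(X[\Omega,\theta])=E(X)[\Omega,\theta]$. Hence $E(Z_B)\subseteq Z_A$. Likewise $Z_A\subseteq Z_B$.

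Now let $X=\sum_{l=1}^n a_l\otimes\eta_l$ with $a_l\in A$ and $\eta_l\in H$. By Proposition \ref{PropZ} and Lemma \ref{LemCons}(2) for $\mathcal Y=X-Z_B$,
\[
\dist(X\xi_\lambda,K_{\tilde\omega_\lambda})^2=\inf_{Y\in Z_B}\omega_\lambda(|X-Y|^2)\to\inf_{Y\in Z_B}\psi(|X-Y|^2)=\inf_{Y\in Z_A}\phi(|X-Y|^2)=\dist(X\xi_\phi,K_{\tilde\phi})^2.
\]
The vectors $X\xi_\phi$ are dense in $L^2(A)\otimes H$, and $\|(v_\lambda\otimes1)X\xi_\phi-X\xi_\lambda\|\to0$ by Proposition \ref{PropIso}(1). So Lemma \ref{LemJ} gives $\tilde J_B\rs\tilde J_A$ along $(v_\lambda\otimes1)$. Together with Proposition \ref{PropIso}(2), this yields
\[
U_\beta=\tilde J_B(J_B\otimes\check J)\ \rs\ \tilde J_A(J_A\otimes\check J)=U_\alpha.
\]
Proposition \ref{PropIso}(3) completes the proof.\qed

\begin{Cor}\label{CorAmen}
Let $\G$ be a locally compact quantum group with $L^\infty(\G)$ $\sigma$-finite, for instance a second countable one. Then $\G$ is amenable if and only if $\check\G$ is co-amenable.
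\end{Cor}

\begin{proof}
A right invariant mean is an equivariant conditional expectation from $(M,\Delta)$ onto $\C$, and $U_\Delta=V$ \cite[Section 1]{DCDR24a}. The proof above gives unit vectors $\zeta_\lambda=v_\lambda1\in H$ such that
\[
\|V(\zeta_\lambda\otimes\eta)-\zeta_\lambda\otimes\eta\|\to0,\qquad\eta\in H.
\]
The existence of such a net is equivalent to co-amenability of $\check\G$ \cite[Theorem 3.1]{BT03}. The converse implication is \cite[Theorem 3.2]{BT03}.
\end{proof}

\section{Outlook}

The proofs above give somewhat more than weak containment. The trivial correspondence is approximated inside a single copy of $L^2(B)$, by isometries which are exactly left $A$-linear.

We have kept the $\sigma$-finiteness hypothesis of \cite{DCDR24b}. It is used only to make $\phi$ and the $\omega_\lambda$ faithful. Removing it by this method would require versions of Lemma \ref{LemJ} and Proposition \ref{PropZ} for non-faithful states, which we do not pursue here.

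\end{document}
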